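\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mt}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\lambda}
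\newcommand{\ep}{\epsilon}
\newcommand{\um}{{\underline m}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\QHS}{$\QQ$HS}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}

\title{Integrality and $p$-adic interpolation of\\
Witten--Reshetikhin--Turaev invariants at all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every simple Lie algebra we prove that the Witten--Reshetikhin--Turaev
invariants of all closed 3-manifolds with colored links are algebraic
integers. For rational homology spheres we extend the Lawrence conjecture to
every simple Lie algebra and all prime power orders, and prove it. We also
treat the primes $p$ which divide the order of the first homology. For such
$p$ the normalized invariants at roots of unity of large $p$-power order are
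the values of one Laurent series, convergent on a $p$-adic annulus.
\end{abstract}

\section{Introduction}

The Witten--Reshetikhin--Turaev invariant (WRT invariant) \cite{Wi,RT}
assigns a complex number $\tau(M,L;\xi)$ to a colored link $L$ in a closed
3-manifold $M$, a simple Lie algebra $\g$ and a root of unity $\xi$. It is
defined as a quotient of finite sums, separately for each $\xi$. The
definition does not show that the denominator cancels, or that the values at
different roots are related.

Both phenomena were first found for the $SO(3)$ invariant \cite{KM} of a
rational homology sphere (\QHS), with $\xi$ of odd prime order $p$.
H.~Murakami \cite{Mu} proved integrality, and T.~Ohtsuki \cite{Oh} extracted
from the invariants a power series $Z$ which does not depend on $p$.
R.~Lawrence \cite{La} conjectured that this series converges $p$-adically to
the invariant. L.~Rozansky \cite{Ro} proved the conjecture for links with odd
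colors. His theorem says that if $p$ does not divide $b=|H_1(M,\ZZ)|$, then
\begin{align}
\tau(M,L;\xi)&\in\ZZ[\xi],\label{i1}\\
\tau(M,L;\xi)&=\Big(\frac bp\Big)\,Z(M,L)(\xi)\qquad
\text{in }\ZZ_p[\xi].\label{i2}
\end{align}

Relation (\ref{i1}) has since been extended in three directions. It holds for
the projective invariants at roots of prime order, by \cite{MR,MW,TY} for
$sl_n$ and by T.~Le \cite{Le3} for all $\g$. It holds at all roots for
$\g=sl_2$, by A.~Beliakova, Q.~Chen and Le \cite{BL,BCL}. It holds for all $\g$
and all roots if $M$ is an integer homology sphere, by K.~Habiro and Le
\cite{Ha,HL}. To our knowledge, the case of higher rank, composite order and
general $M$ has remained open.

Relation (\ref{i2}) has been extended by means of unified invariants. These
are known for integer homology spheres and all $\g$ \cite{Ha,HL}, and for
\QHS\ and $\g=sl_2$ \cite{Le4,BBL,Bu}. For a \QHS\ in higher rank Le
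constructed the series $Z$ \cite{Le2,Le3} and, for $sl_n$, conjectured a bound
on the primes in its denominators \cite[Conjecture 1.9]{Le2}. For $p\mid b$ we
know of no analog of (\ref{i2}), even for $sl_2$. The invariant of \cite{BBL}
covers roots of such orders, but it lies in a ring where $p$ is inverted. That
ring imposes no relation between the values at the orders $p,p^2,p^3,\dots$

In this paper we prove integrality for all $\g$, $M$, $L$ and $\xi$. We prove
(\ref{i2}) for all $\g$ and all prime power orders coprime to $b$, which also
settles Le's conjecture. We then remove the condition $p\nmid b$. The price is
that negative powers of $\xi-1$ must be allowed and that the order of $\xi$
must be large. We do not construct a unified invariant of \QHS\ in higher
rank: our interpolation results concern prime power orders only.

Several of our tools come from earlier work. Induction on knot surgeries,
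with gaussian sums compared to gaussian integrals, is Rozansky's method
\cite{Ro}. The transforms $\cL_s$ below are the Laplace transforms of
\cite{Le2,BL}, and the use of colored lens spaces comes from \cite{BBL}. The
filtration of links by detours is due to M.~Goussarov \cite{Go,BN}; for a
related use of singular links in \QHS\ see \cite{KL}. The observation that the
mapping class group preserves an integral skein algebra appears for $SU(2)$ in
J.~March\'e's notes \cite{Ma}. We combine it with open book decompositions.
Our proofs use neither unified invariants nor any earlier integrality theorem
for 3-manifolds.

\section{Notations, background and statement of results}

We begin with Lie-theoretic notations. Let $\g$ have rank $\ell$, $N$ positive
roots, Weyl group $W$, weight lattice $X$, root lattice $Y$, fundamental
weights $\omega_i$ and dual Coxeter number $h^\vee$. Put $\rho=\sum\omega_i$.
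Short roots have $(\alpha,\alpha)=2$, long roots have $(\alpha,\alpha)=2d$,
and $D$ is the determinant of the Cartan matrix. We set
\[
q=t^{2D},\qquad h=t-1,\qquad \br{\la,\mu}=2D(\la,\mu),\qquad
Q(\la)=\tfrac12\br{\la,\la}.
\]
The form $Q$ takes integer values on $X$. Let $X^\sharp\supset X$ be the
lattice dual to $X$ with respect to $\br{\ ,\ }$. For $\mu\in X^\sharp$ we
denote by $z^\mu$ the function $\la\mapsto t^{\br{\mu,\la}}$ on $X$. A
fractional power $t^a$ means the series $(1+h)^a$. It lies in $R[[h]]$ whenever
$a$ lies in a subring $R\subset\QQ$.

All 3-manifolds are closed, connected and oriented. Links are oriented and,
unless stated otherwise, framed. A \emph{color} is a strictly dominant weight
$\la$; it stands for the simple module of highest weight $\la-\rho$. We write
$K_\la$ for a knot $K$ of color $\la$. We use the following standard
properties of the quantum invariant $J_L$ of a colored link in $S^3$
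\cite{Tu,Le1,Le3}.
\begin{itemize}
\item[(J1)] $J_L\in\ZZ[t^{\pm1}]$. The 0-framed unknot has the invariant
$[\la]$, and a unit increase of framing multiplies $J_L$ by $\theta_\la$, where
\[
[\la]=\psi^{-1}\sum_{w\in W}\sgn(w)\,z^{w\rho},\qquad
\psi=\sum_{w\in W}\sgn(w)\,t^{\br{w\rho,\rho}},\qquad
\theta_\la=t^{Q(\la)-Q(\rho)}.
\]
\item[(J2)] A 0-framed meridian of color $\nu$ around $K_\la$ multiplies $J_L$
by the character $\chi_\nu=\sum\sgn(w)z^{w\nu}/\sum\sgn(w)z^{w\rho}$.
\item[(J3)] Let $J^0_L$ be the invariant of $L$ with all framings set to zero.
Its alternating sum over the resolutions of $i$ double points is divisible by
$h^i$.
\item[(J4)] Extend $J_L$ to all $\la\in X$ by $W$-antisymmetry in each color.
Let $t=\xi$ be a root of unity such that $\xi^{2D}$ has order at least
$dh^\vee$. Then $\psi\neq0$ and $J_L$ is periodic in $\la$. There is an affine
Weyl group, preserving $\rho+Y$, such that $[\la]J_L$ is invariant and $J_L$
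vanishes on the walls. The colors inside its fundamental alcove label the
simple objects of a ribbon fusion category $\cC_\xi$, whose link invariants are
the numbers $J_L(\xi)$ \cite{AP,Sa}.
\end{itemize}
We write $\Av$ for the mean value of a periodic function on $X$ or $X^m$. It
can be computed from the values at colors.

\begin{definition}[cf.\ \cite{RT,Le3}]
Let $M$ be obtained by surgery on an $m$-component link $L_0\subset S^3$, whose
linking matrix $B$ has $\sigma_+$ positive, $\sigma_-$ negative and $\sigma_0$
zero eigenvalues. Then
\begin{equation}\label{tau}
\tau(M,L;\xi)=\frac{\Av\big([\la_1]\cdots[\la_m]\,J_{L_0\cup L}\big)}
{\Delta_+^{\sigma_+}\,\Delta_-^{\sigma_-}\,\cD^{\sigma_0}},\qquad
\Delta_\pm=\Av\big([\la]^2\theta_\la^{\pm1}\big),\qquad
\cD=\sqrt{\Delta_+\Delta_-}.
\end{equation}
Here $t=\xi$ and $\la_1,\dots,\la_m$ are the colors of $L_0$. We call $\xi$
\emph{admissible} if it is as in (J4) and $\Delta_\pm\ne0$. The
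\emph{projective} invariant is defined in the same way, with the means taken
over $\rho+Y$.
\end{definition}

For an antisymmetric periodic function $f$ we have
$\Av([\la]f)=|W|\,\psi^{-1}\Av(z^\rho f)$. Completing the square, we find that
for $\eta=\pm1$
\begin{equation}\label{Delta}
\Delta_\eta=|W|\,\psi^{-1}(-\eta)^N\xi^{-3\eta Q(\rho)}\,g_\eta,\qquad
\text{where}\quad g_s=\Av\big(\xi^{sQ(\la)}\big).
\end{equation}
Recall that a nonzero quadratic gaussian sum is a positive number times a root
of unity. The role of the Legendre symbol in (\ref{i2}) will be played by the
abelian invariant (cf.\ \cite{MOO}) of a \QHS
\[
\gamma(M;\xi)=g_1^{-\sigma_+}g_{-1}^{-\sigma_-}
\Av\big(\xi^{\frac12\sum B_{ij}\br{\la_i,\la_j}}\big).
\]
Both $\tau$ and $\gamma$ are multiplicative under connected sum.

Finally we fix $p$-adic notations. We embed $\overline\QQ\subset\CC$ in
$\CC_p$. The roots of unity with $|\xi-1|<1$ are those whose order $k$ is a
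power of $p$, and $|\xi-1|=p^{-1/\varphi(k)}$ for $k>1$. For such $\xi$ the
power $\xi^a$ makes sense for $a\in\ZZ_{(p)}$. If $f$ is a series in $h$, then
$f(\xi)$ is its sum at $h=\xi-1$. For $r\in p^{\QQ}$, $r<1$, put
\[
\cE_r=\Big\{\sum_{n\in\ZZ}a_nh^n:\ a_n\in\ZZ_p,\ \ |a_n|r^n\to0
\text{ as }n\to-\infty\Big\},\qquad \cE=\bigcup_r\cE_r.
\]
The elements of $\cE_r$ converge on the annulus $r\le|h|<1$. Let
$0\neq f\in\cE$, and let $n$ be the least index at which $|a_n|$ is maximal.
The $n$-th term dominates all others when $|h|$ is close to 1, so
\begin{equation}\label{newton}
|f(\xi)|=|a_n|\,|\xi-1|^n\qquad\text{for all $\xi$ of large $p$-power order.}
\end{equation}
In particular, an element of $\cE$ is determined by its values at these roots.

\begin{mt}
Let $\g$ be a simple Lie algebra and let $L$ be a colored link in a 3-manifold
$M$.
\begin{itemize}
\item[(1)] For every admissible $\xi$ the number $\tau(M,L;\xi)$ is an
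algebraic integer. The same is true for the projective invariant.
\item[(2)] Let $M$ be a \QHS\ and $b=|H_1(M,\ZZ)|$. There is a unique series
$Z(M,L)\in\ZZ[1/b][[h]]$ such that for every prime $p\nmid b$ and every
admissible $\xi$ of $p$-power order
\begin{equation}\label{main2}
\tau(M,L;\xi)=\gamma(M;\xi)\,Z(M,L)(\xi).
\end{equation}
\item[(3)] Let $M$ be a \QHS\ and let $p$ be any prime. There is a unique
Laurent series $Z_p(M,L)\in\cE$ such that for all $\xi$ of sufficiently large
$p$-power order
\begin{equation}\label{main3}
\tau(M,L;\xi)=\gamma(M;\xi)\,Z_p(M,L)(\xi).
\end{equation}
\end{itemize}
\end{mt}

We will see that all roots of large $p$-power order are admissible and have
$\gamma(M;\xi)\ne0$.

\begin{remark}\label{rem}
Let $\xi$ have order $k$, a power of a prime $p\nmid 2dDb$. Then $\tau$ equals
the projective invariant and $\gamma=\big(\frac bk\big)^\ell$, a power of the
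Jacobi symbol (see Section~\ref{s4}). So for $\g=sl_2$ and $k=p$, parts (1) and
(2) are Rozansky's theorem. For any $\g$, eq.~(\ref{main2}) with $k=p$ implies
the congruences modulo $p$ which characterize the series of Ohtsuki and Le.
Hence $Z(M)$ is that series, and its coefficients in the variable $q-1$ lie in
$\ZZ[1/2Db]$. For $sl_n$ this ring is contained in $\ZZ[1/(n!\,b)]$, which
proves \cite[Conjecture 1.9]{Le2}.
\end{remark}

\begin{corollary}\label{iwasawa}
Let $M$ be a \QHS\ and let $p$ be any prime. Either $\tau(M,L;\xi)=0$ for all
$\xi$ of large $p$-power order $k$, or there are constants $a\in\frac12\ZZ$
and $n\in\ZZ$ such that for all these $\xi$
\[
v_p\big(\tau(M,L;\xi)\big)=a+n/\varphi(k).
\]
\end{corollary}

\begin{remark}
Negative powers of $h$ cannot be avoided in part (3). Let $\g=sl_2$, let $p$
be odd, and let $M$ be the $p$-surgery on the unknot. Then eq.~(\ref{lens})
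below gives $Z_p(M)=t^{3-p}/(t^2-t^{-2})$. The restriction to \QHS\ is also
needed: $\tau(S^1\times S^2;\xi)^2=-k/\psi^2$, so Corollary~\ref{iwasawa} fails
for this manifold.
\end{remark}

Part (1) is a special case of a statement about categories. For a ribbon fusion
category $\cC$, eq.~(\ref{tau}) defines an invariant $\tau_\cC$ if $\Av$ is
replaced by the sum over simple objects, provided that $\Delta_\pm\neq0$. It
extends to colored ribbon graphs in $M$ \cite{Tu,Br}.

\begin{theorem}\label{cat}
Let $\cC$ be a ribbon fusion category over $\CC$ such that $\Delta_\pm\ne0$ and
$\Delta_+/\Delta_-$ is a root of unity, for example a modular category. If the
invariants of all colored links in $S^3$ are algebraic integers, then so are
all the numbers $\tau_\cC(M,L)$.
\end{theorem}

\noindent\emph{Sketch of the proof of Main Theorem.}
For part (1) we write $\tau$ as the trace of the monodromy of an open book. The
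monodromy normalizes a bounded set of link operators, and this forces its
eigenvalues to be integral. For part (2) we expand a link in a \QHS\ in a
$p$-adically convergent sum of links in a ball (Proposition~\ref{links}). This
gives enough control over the dependence on a color to perform one more
surgery. For part (3) we note that, to any finite order in $t-\xi$, a surgery
with coefficient divisible by $p$ is a linear combination of surgeries with
coefficients prime to $p$ (Lemma~\ref{local}). So part (2) supplies an estimate
at each root of unity. Proposition~\ref{annulus} turns these estimates into
convergence on an annulus.

\section{Preliminary results}

For a ring $R\subset\QQ$ let
$\cP_R=R[[h,z^{\omega_1}-1,\dots,z^{\omega_\ell}-1]]$, and let $\mm$ be the
ideal generated by these $\ell+1$ variables. An element $F\in\cP_R$ has a value
$F(\la)\in R[[h]]$ at each color. Note that
\begin{equation}\label{madic}
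\text{if $h^n$ divides $F(\la)$ for all colors $\la$, then $F\in\mm^n$.}
\end{equation}
Indeed, if $F_j$ is the lowest homogeneous part of $F$, then the coefficient of
$h^j$ in $F(\la)$ is the nonzero polynomial
$F_j(1,\br{\omega_1,\la},\dots,\br{\omega_\ell,\la})$.

\begin{lemma}\label{knot}
Let $K\cup L\subset S^3$, where the knot $K$ has framing zero and $L$ has fixed
colors. There is $F\in\cP_\ZZ$ such that $J_{K_\la\cup L}=[\la]F(\la)$ for all
colors $\la$.
\end{lemma}

For $sl_2$ much more is known \cite{Ro,Ha,GW}. We prove the lemma in the
Appendix. Our first task is to transfer it from $S^3$ to a \QHS.

Let $M$ be a \QHS\ and $R=\ZZ[1/b]$. Consider the free $R$-module on isotopy
classes of unframed ordered links in $M$. A \emph{marked link} is a singular
link with $i$ double points and $j$ detours. A \emph{detour} consists of an arc
of the link together with an alternative arc having the same ends. The detours
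are disjoint from each other and from the double points. We identify a marked
link with the alternating sum of its $2^{i+j}$ resolutions, and we call $2i+j$
its \emph{weight}. Let $\cG_n$ be the span of the marked links of weight at
least $n$. Let $\cV_n$ be the span of the singular links which lie in a ball
and have at least $n/2$ double points.

\begin{lemma}\label{detour}
$\cG_n\subset\cV_n+\cG_{n+1}$. If $M=S^3$, then $\cG_n\subset\cV_n$.
\end{lemma}

\begin{proof}
The second claim is Goussarov's \cite{Go}, but we prove both together. We take
a marked link of weight at least $n$ and use induction on $j$.

Let $j=0$. Move the double points and a short arc of each component into a ball
by an isotopy. Then replace the remaining edges, one at a time, by arcs inside
the ball. Each replacement changes the element by a marked link with one
detour, which lies in $\cG_{n+1}$. In $S^3$ no replacement is needed.

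Let $j>0$. Fix everything except the two arcs $a,a'$ of one detour, and denote
the marked link by $(a,a')$. A homotopy of $a'$ with fixed ends is a sequence
of isotopies and crossing changes. Passing $a'$ through $a$ changes nothing.
Any other crossing change alters $(a,a')$ by a marked link with one more double
point, in which the one or two detours involved are replaced by the arcs that
cross. This link has weight at least $n$ and fewer detours. So modulo elements
covered by the induction hypothesis, $(a,a')$ depends only on the loop
$x=a'a^{-1}\in\pi_1(M)$, and it vanishes for $x=1$. This finishes the proof for
$S^3$.

In general, let $f(x)$ be the class of $(a,a')$ modulo $\cV_n+\cG_{n+1}$. Put
on $a$ two successive detours which represent $x$ and $y$. The resulting marked
link lies in $\cG_{n+1}$, and its class is $\pm(f(xy)-f(x)-f(y))$. Hence $f$ is
a homomorphism from $\pi_1(M)$ to an $R$-module. It factors through
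$H_1(M,\ZZ)$, which is annihilated by $b$, so $f=0$.
\end{proof}

\begin{proposition}\label{links}
Let $K\cup L$ be a link in a \QHS\ $M$, where $K$ has self-linking number
$s\in R=\ZZ[1/b]$ and $L$ has fixed colors. There is $F\in\cP_R$ such that
\[
\tau(M,K_\la\cup L;\xi)=\tau(M;\xi)\;\theta_\la^s\,[\la]\,F(\la)\big|_{t=\xi}
\]
for all colors $\la$, all primes $p\nmid b$ and all admissible $\xi$ of
$p$-power order.
\end{proposition}

\begin{proof}
By Lemma~\ref{detour} there are elements $x_n\in\cV_n$ such that
\begin{equation}\label{expand}
K\cup L-(x_0+\dots+x_{n-1})\in\cG_n\qquad\text{for all }n.
\end{equation}
They do not depend on $\la$, $p$ or $\xi$. For a link with colors $\la_i$ and
self-linking numbers $s_i$ put $\tau^0=\tau\prod\theta_{\la_i}^{-s_i}$. This is
an invariant of unframed links. We claim that for fixed $\xi$ and fixed colors
\begin{equation}\label{small}
|\tau^0(x)|\le C\,|\xi-1|^{n/4}\qquad\text{for all $n$ and all }x\in\cG_n.
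\end{equation}

Present $M$ by surgery on $L_0$, and push the marked links into
$S^3\setminus L_0$. Let $L'$ be a resolution, and let $l_i$ be the vector of
linking numbers of its $i$-th component with $L_0$. The zero framing in $S^3$
has self-linking number $-l_i^TB^{-1}l_i$ in $M$. So by (\ref{tau}),
$\tau^0(L')$ is a fixed finite linear combination, over colorings of $L_0$, of
the values at $\xi$ of the series
\[
J^0_{L_0\cup L'}\prod_i\theta_{\la_i}^{\,l_i^TB^{-1}l_i}\in R[[h]].
\]
Regard this series as an invariant of links in $S^3$, with $B$ a constant
matrix. The coefficient of $h^j$ in the product over $i$ is a polynomial of
degree at most $2j$ in linking numbers. By (J3) and the Leibniz rule, the
coefficient of $h^j$ in the whole series is a Vassiliev invariant of order at
most $2j$. By the second claim of Lemma~\ref{detour} it vanishes on $\cG_n$ for
$j<n/4$. Since $R\subset\ZZ_p$, this proves (\ref{small}).

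For a link in a ball $\tau^0=\tau(M)J^0$. So (\ref{expand}) and (\ref{small})
give
\[
\tau^0(K_\la\cup L)=\tau(M;\xi)\sum_{n\ge0}J^0(x_n)\big|_{t=\xi}.
\]
By Lemma~\ref{knot}, $J^0(x_n)=[\la]F_n(\la)$ with $F_n\in\cP_R$. By (J3) and
(\ref{madic}), $F_n\in\mm^{\lceil n/2\rceil}$. We take for $F$ the sum
$\sum F_n$, multiplied by the framing factors of $L$.
\end{proof}

We turn to gaussian sums. Fix $p$ and write $X_{(p)}=X\otimes\ZZ_{(p)}$. For
$0\ne s\in\ZZ_{(p)}$ and $\mu\in X^\sharp$ put
\[
\cL_s(z^\mu)=\begin{cases}t^{-Q(\mu)/s}&\text{if }\mu\in sX_{(p)},\\
0&\text{otherwise.}\end{cases}
\]
This series lies in $\ZZ_{(p)}[[h]]$. We extend $\cL_s$ linearly over the
functions of $t$.

\begin{lemma}\label{gauss}
Let $\xi$ have $p$-power order $k$. If $\mu\in sX_{(p)}$, then
\begin{equation}\label{gs}
\Av\big(\xi^{sQ(\la)+\br{\mu,\la}}\big)=g_s\,\cL_s(z^\mu)(\xi).
\end{equation}
There is $k_0(s)$ such that for $k\ge k_0(s)$, eq.~(\ref{gs}) holds for all
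$\mu\in X^\sharp$, the sums $g_s,g_{\pm1}$ are nonzero, and
$v_p(g_s/g_{\pm1})=\ell\,v_p(s)/2$.
\end{lemma}

\begin{proof}
The first claim follows from the substitution $\la\mapsto\la-\mu/s$. Put
$P=(k/s)X^\sharp\otimes\ZZ_{(p)}$. For large $k$ we have $P\subset X_{(p)}$ and
$sQ(P)\subset k\ZZ_{(p)}$. Then $P$ is the radical of the form
$\xi^{s\br{\ ,\ }}$, and $\xi^{sQ}$ is $P$-periodic. Hence
$g_s\overline{g_s}=[X_{(p)}:P]^{-1}$, which gives the claims about $g_s$. If
$\mu\notin sX_{(p)}$, then the character $\xi^{\br{\mu,\cdot}}$ is nontrivial on
$P$, and the mean vanishes.
\end{proof}

Next we describe $\cL_s$ near a root $\xi$ of $p$-power order $k\geq1$. Put
$t=\xi e^\ep$. Let $\cM_\xi$ be the ring of functions $G$ from colors to
$\CC_p[[\ep]]$ with the following property: for every $n$, the coefficient of
$\ep^n$ is a polynomial in $\la$ of degree at most $n$ on each class
$c\in X/kX$. It contains all $z^\mu$. Congruences between functions are
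understood pointwise. Let $G_c$ be the series with polynomial coefficients
which represents $G$ on the class $c$, and let $\nabla^2$ be the Laplacian of
$\br{\ ,\ }$. For $x\in\QQ$, and for $s$ with $g_s\neq0$, we define
\[
\Gamma_x(G)=k^{-\ell}\sum_{c}
\exp\Big(-\frac{x\nabla^2}{2\ep}\Big)G_c\Big|_{\la=0},\qquad
\Lambda_s(G)=g_s^{-1}\,\Gamma_{1/s}\big(\xi^{sQ(\la)}G\big).
\]

\begin{lemma}\label{local}
$\Lambda_s$ is a $\CC_p[[\ep]]$-linear map $\cM_\xi\to\CC_p[[\ep]]$ with the
following properties.
\begin{itemize}
\item[(a)] If $G\equiv0\pmod{\ep^n}$, then
$\Lambda_s(G)\equiv0\pmod{\ep^{\lceil n/2\rceil}}$.
\item[(b)] The constant term of $\Lambda_s(G)$ is
$g_s^{-1}\Av\big(\xi^{sQ(\la)}\,G|_{\ep=0}\big)$.
\item[(c)] If (\ref{gs}) holds for $\mu$, then $\Lambda_s(z^\mu)$ is the Taylor
expansion of $\cL_s(z^\mu)$ at $\xi$.
\item[(d)] Let $g_1\ne0$. For every $n$ there are a linear combination $\chi$
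of characters $\chi_\nu$ and constants $a_u$, where $u=1,1+k,\dots,1+nk$, such
that
\[
\Lambda_s(G)\equiv\sum_ua_u\,\Lambda_u(\chi G)\pmod{\ep^n}
\qquad\text{for all }G\in\cM_\xi.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Consider a term of $G_c$ which is $\ep^a$ times a homogeneous polynomial. If the
degree is odd, it contributes nothing to $\Gamma_x$. If the degree is
$2j\le a$, it contributes a multiple of $x^j\ep^{a-j}$. This proves (a) and
(b). Since $j\le a-j$, it also shows that $\Gamma_x(G)$ modulo $\ep^n$ is a
polynomial in $x$ of degree less than $n$. Claim (c) follows from
\[
\Gamma_{1/s}\big(\xi^{sQ(\la)}z^\mu\big)
=\Av\big(\xi^{sQ(\la)+\br{\mu,\la}}\big)\,e^{-\ep Q(\mu)/s}.
\]

To prove (d), let $z(\la)$ be the point $\mu\mapsto\xi^{\br{\mu,\la}}$ of the
torus $\mathrm{Hom}(X,\CC_p^\times)$. If $z(\la')=1$, then
$\xi^{Q(\la+\la')}=\xi^{Q(\la)}\xi^{Q(\la')}$ for all $\la$, and $g_1\neq0$
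forces $\xi^{Q(\la')}=1$. So $\xi^{Q(\la)}$ depends only on $z(\la)$. By the
Chinese remainder theorem, some Laurent polynomial $\chi$ on the torus agrees
to order $2n$ with the constant $\xi^{(s-1)Q(\la)}$ at each of the finitely many
points $z(\la)$. After averaging over $W$, it is a linear combination of
characters. In $\cM_\xi$ we have $\chi\equiv\xi^{(s-1)Q(\la)}\pmod{\ep^{2n}}$.
Therefore
\[
g_s\Lambda_s(G)\equiv\Gamma_{1/s}\big(\xi^{Q(\la)}\chi G\big)\pmod{\ep^n},
\qquad g_1\Lambda_u(\chi G)=\Gamma_{1/u}\big(\xi^{Q(\la)}\chi G\big).
\]
It remains to apply Lagrange interpolation in $x$ with the nodes $1/u$.
\end{proof}

The next lemma handles surgeries whose coefficient is a $p$-adic unit.

\begin{lemma}\label{unit}
Let $R=\ZZ[1/b']$ for a positive integer $b'$, and let $s\in R^\times$. The map
$\cT_s(F)=\cL_s(z^\rho[\la]F)$ on Laurent polynomials in $t$ and
$z^{\omega_i}$ is the same for all $p\nmid b'$. It extends to a continuous map
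$\cT_s:\cP_R\to R[[h]]$. If $p\nmid b'$ and $\xi$ is admissible of $p$-power
order, then $z^\rho[\la]F\in\cM_\xi$ for $F\in\cP_R$, and the Taylor expansion
of $\cT_s(F)$ at $\xi$ is $\Lambda_s(z^\rho[\la]F)$.
\end{lemma}

\begin{proof}
For $\mu\in X$ we have
\[
\cT_s(z^\mu)=\psi^{-1}\sum_w\sgn(w)\,t^{-Q(\rho+\mu+w\rho)/s}
=t^{-(Q(\rho+\mu)+Q(\rho))/s}\,\big[-(\rho+\mu)/s\big].
\]
The coefficients of $[\nu]$ as a series in $h$ are polynomials in $\nu$ with
integer values on $X$. So they take values in $R$ on $X\otimes R$, and
$\cT_s(z^\mu)\in R[[h]]$. Since $\psi$ vanishes to order $N$ at $h=0$,
Lemma~\ref{local}(a),(c) with $\xi=1$ shows that $\cT_s$ maps the Laurent
polynomials in $\mm^{2n}$ to $h^{n-N}R[[h]]$. Thus $\cT_s$ extends.

Now let $\xi$ be admissible. Then $\psi(\xi)\ne0$, and $g_s\neq0$ because $g_s$
is a Galois conjugate of $g_1$. The series $F$ converges at the points
$(\xi,z(\la))$, and its Taylor expansions there show that $F\in\cM_\xi$. The
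last claim holds for Laurent polynomials by Lemma~\ref{local}(c). Each
coefficient of $\Lambda_s(z^\rho[\la]F)$ is a fixed finite linear combination of
Taylor coefficients of $F$ at these points. So for $F\in\mm^n$ and
$n\to\infty$, each coefficient on either side tends to zero $p$-adically. The
claim follows for all $F$.
\end{proof}

The following proposition handles arbitrary nonzero coefficients. For
$f=\sum a_nh^n\in\cE_r$ and $r\le x\le1$ we use the multiplicative norms
$|f|_x=\sup|a_n|x^n$. They satisfy
\begin{equation}\label{maxp}
|f|_x\le\max(|f|_r,1).
\end{equation}

\begin{proposition}\label{annulus}
Let $s\ne0$ be an integer. Suppose that all roots of unity in the annulus
$r\le|h|<1$ have order at least $k_0(s)$. Then there are $r'\in[r,1)$ and
$C'\ge1$ with the following property. Let $G$ be a function from colors to
$\cE_r$ such that
\begin{itemize}
\item[(i)] $|G(\la)|_r\le C$ for all $\la$, where $C\ge1$;
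\item[(ii)] the expansion of $G$ at each root of unity $\xi$ in the annulus
lies in $\cM_\xi$.
\end{itemize}
Then there is $\widetilde G\in\cE_{r'}$ with $|\widetilde G|_{r'}\le CC'$,
whose expansion at each root of unity in the annulus $r'\le|h|<1$ is
$\Lambda_s(G)$.
\end{proposition}

\begin{proof}
Write $\la=\rho+\sum n_i\omega_i$ with $n_i\ge0$. For a multi-index
$\um=(m_1,\dots,m_\ell)$ put
\[
P_\um(y)=\prod_{i=1}^\ell\prod_{j=0}^{m_i-1}(y_i-t^j),\qquad
D_\um=P_\um(t^{m_1},\dots,t^{m_\ell}),\qquad
o_k(\um)=\sum_i\lfloor m_i/k\rfloor.
\]
We regard $P_\um$ as a function of $\la$ by setting $y_i=t^{n_i}$. Then it is a
$\ZZ[t^{\pm1}]$-linear combination of the $z^\mu$, $\mu\in X^\sharp$. Let $S_i$
be the operator which shifts $n_i$ by 1. Newton's interpolation formula reads
\begin{equation}\label{mahler}
G=\sum_\um a_\um P_\um,\qquad a_\um=c_\um/D_\um,\qquad
c_\um=\big(P_\um(S_1,\dots,S_\ell)\,G\big)(\rho).
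\end{equation}
The sum is finite at each color, and $|c_\um|_r\le C$.

We first bound $a_\um$. Let $\xi$ be a root of order $k$ in the annulus. Any $k$
consecutive factors $S_i-t^j$ multiply to $S_i^k-1$ modulo $\ep$. By (ii), a
product of $n$ operators of the form $S_i^k-1$ makes $G$ divisible by $\ep^n$.
So $c_\um$ vanishes at $\xi$ to order at least $o_k(\um)$, which is the exact
order of vanishing of $D_\um$. The polynomial $D_\um$ has no other zeros in the
annulus, so $a_\um$ is analytic there. Since $|D_\um|_1=1$, the coefficients of
$a_\um$ lie in $\ZZ_p$, that is, $a_\um\in\cE_r$. From $|t^j-1|_r\ge|j|\,r$ and
$|m!|\ge p^{-m}$ we get $|D_\um|_r\ge(r/p)^{|\um|}$, where $|\um|=\sum m_i$.
Choose an integer $c$ with $r^c\le r/p$. Applying (\ref{maxp}) to
$h^{c|\um|}a_\um$, we obtain
\begin{equation}\label{abound}
|a_\um|_x\le C\,x^{-c|\um|}\qquad\text{for }r\le x<1.
\end{equation}

Next we bound $\cL_s(P_\um)\in\ZZ_p[[h]]$. Every value of $P_\um$ vanishes at
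$\xi$ to order at least $o_k(\um)$. By Lemma~\ref{local}(a),(c), $\cL_s(P_\um)$
vanishes there to order at least $o_k(\um)/2$. So it is divisible in
$\ZZ_p[[h]]$ by $\Phi_k(t)^{\lceil o_k(\um)/2\rceil}$, where $\Phi_k$ is the
cyclotomic polynomial. For $x\ge|\xi-1|$ we have
$|\Phi_k|_x=x^{\varphi(k)}\le x^{k/2}$, so this divisor has norm at most
$x^{(|\um|-\ell k)/4}$. Pick $4(c+1)$ distinct orders $k$ which occur in the
annulus, and choose $r'<1$ larger than $|\xi-1|$ for all of them. The
corresponding divisors are coprime. Hence, with $c'=\ell\sum k/4$,
\begin{equation}\label{lbound}
|\cL_s(P_\um)|_x\le x^{(c+1)|\um|-c'}\qquad\text{for }r'\le x<1.
\end{equation}

By (\ref{abound}) and (\ref{lbound}), the series
$\widetilde G=\sum a_\um\cL_s(P_\um)$ converges in every norm $|\ |_x$ with
$r'\le x<1$. Its sum lies in $\cE_{r'}$, and
$|\widetilde G|_{r'}\le C\,(r')^{-c'}$. Its Taylor expansion at a root $\xi$ in
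the smaller annulus may be computed term by term, and it equals
$\sum a_\um\Lambda_s(P_\um)$. Since $P_\um\equiv0\pmod{\ep^{o_k(\um)}}$,
eq.~(\ref{mahler}) and Lemma~\ref{local}(a) show that this is $\Lambda_s(G)$.
\end{proof}

\section{Proof of Main Theorem}\label{s4}

We start with integrality, which does not depend on the previous section.

\begin{proof}[Proof of Theorem \ref{cat}]
Put $\kappa=\Delta_+/\cD$. This is a root of unity, and we write $\doteq$ for
equality up to a power of $\kappa$. The twists of the simple objects $V_i$ are
roots of unity as well, by Vafa's theorem \cite[\S8.18]{EGNO}. Let $\Sigma$ be a
surface of genus $n\ge1$ with one boundary circle.

\smallskip\noindent\emph{Step 1: operators of cobordisms.}
We use the standard presentation of cobordisms by tangles
\cite[Ch.~IV]{Tu}, \cite{MP}. Consider framed tangles $T$ in a cube which
consist of $n$ arcs joining adjacent bottom points, $n$ arcs joining adjacent
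top points, $m$ closed surgery components and a colored link. Removing
neighborhoods of the arcs and performing the surgery gives a cobordism from
$\Sigma$ to $\Sigma$ which contains a link. Every connected cobordism with
product side boundary arises in this way. Composition corresponds to stacking
of tangles, where the $n$ new circles become surgery components. If we close $T$
up and do surgery on the closed arcs as well, we get the \emph{closure} of the
cobordism. The closure of a mapping cylinder is the open book with that
monodromy.

Let $H$ be the direct sum of the objects
$\bigotimes_{a=1}^n(V_{i_a}\otimes V_{i_a}^*)$ over all $i_1,\dots,i_n$. We
define $E(T)\in\End_\cC(H)$ by its blocks. Color the bottom arcs by $V_{i_a}$,
the top arcs by $V_{j_a}$ and the surgery components by $\sum\dim(V_i)V_i$.
Evaluate the tangle in $\cC$, and multiply by $\cD^{-n-m}\prod\dim V_{j_a}$. If
$\tr$ is the categorical trace, then by construction
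\begin{equation}\label{trace}
E(T'T)=E(T')E(T),\qquad \tr E(T)\doteq\tau_\cC(\text{closure}).
\end{equation}

If $T$ and $T'$ present the same cobordism with the same link, then
$E(T)\doteq E(T')$. Indeed, for $f\in\End_\cC(H)$ the number $\tr(fE(T))$ is a
fixed linear combination of invariants of ribbon graphs in a closed manifold,
times a power of $\kappa$ which does not depend on $f$. This manifold is the
cobordism glued to a fixed handlebody, which contains the arcs and a coupon
labeled by a block of $f$. The claim follows because the trace form on
$\End_\cC(H)$ is nondegenerate.

\smallskip\noindent\emph{Step 2: the algebra of links.}
Let $\cS$ be the set of all $\kappa^jE(T)$, where $T$ presents
$\Sigma\times[0,1]$ with a colored link. It is a monoid, whose unit $e$ comes
from the empty link. Let $A\subset\End_\cC(H)$ be its linear span. The closure
of $\Sigma\times[0,1]$ is the connected sum of $2n$ copies of $S^1\times S^2$,
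which is obtained by surgery on $2n$ unknots. So by (\ref{trace}) and our
assumption on links,
\begin{equation}\label{bounded}
\cD^{2n}\tr x\ \text{ is an algebraic integer for all }x\in\cS.
\end{equation}

The mapping cylinder of a Dehn twist is obtained from $\Sigma\times[0,1]$ by
surgery on one curve, so its operator lies in $A$. Hence every mapping class
$\phi$ gives an invertible element $u_\phi\in A$, and
\[
u_\phi u_{\phi'}\doteq u_{\phi\phi'},\qquad u_\phi\,\cS\,u_\phi^{-1}=\cS.
\]
The Dehn twist along the meridian of an arc changes the framing of that arc.
Since the twists of $\cC$ have finite order, so does the corresponding element
of $A$. The conjugates of this Dehn twist generate the mapping class group
\cite[Ch.~4]{FM}. Therefore the determinant of $u_\phi$ in any
finite-dimensional $A$-module is a root of unity.

Let $\bar A$ be the quotient of $A$ by the kernel of the form $\tr(xy)$.
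Nilpotent endomorphisms have trace zero, so this kernel contains the radical.
Thus $\bar A$ is a product of matrix algebras $\bar A_a$, and
$\tr=\sum c_a\mathrm{Tr}_a$, where $\mathrm{Tr}_a$ is the matrix trace. A rank
one idempotent of $\bar A_a$ lifts to an idempotent of $A$. So $c_a$ is the
dimension of an object of $\cC$, and it is an algebraic integer.

\smallskip\noindent\emph{Step 3: boundedness.}
Fix a non-archimedean absolute value on $\CC$. Choose $y_j\in\cS$ whose images
form a basis of $\bar A$. The functions $\tr(xy_j)$ are linear coordinates on
$\bar A$, so by (\ref{bounded}) the image of $\cS$ in $\bar A$ is bounded. Let
$\|\cdot\|$ be the largest absolute value of an entry of a matrix in
$\bar A_a$. The matrix units are fixed linear combinations of the $y_j$, and
$u_\phi y_ju_\phi^{-1}\in\cS$. So the conjugates of the matrix units by all
$u_\phi$ form a bounded set. In other words,
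$\|u_\phi\|\,\|u_\phi^{-1}\|\le C$ with $C$ independent of $\phi$. Since
$|\det u_\phi^{-1}|=1$, we have $\|u_\phi^{-1}\|\ge1$, and so
$\|u_\phi\|\le C$.

It follows that the products $u_\phi x$ with $x\in\cS$ form a bounded monoid in
$\bar A$. Hence their eigenvalues in each $\bar A_a$ have absolute value at most
1, and $|\tr(u_\phi x)|\le1$. This holds for every non-archimedean absolute
value on $\CC$, so $\tr(u_\phi x)$ is an algebraic integer.

Every 3-manifold $M$ is an open book with connected binding \cite{My}, and
after stabilization the page has genus $n\ge1$. A page retracts to a graph, so
$L$ can be moved off one page. Then (\ref{trace}) gives
$\tau_\cC(M,L)\doteq\tr(u_\phi x)$, where $\phi$ is the monodromy and
$x\in\cS$.
\end{proof}

\begin{proof}[Proof of part (1)]
By (J4), the invariant either vanishes or changes at most by a sign when the
colors of $L$ are moved into the alcove. Also by (J4), the means in (\ref{tau})
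are constant multiples of sums over the alcove, and the constant cancels. So
$\tau=\tau_\cC$, where $\cC$ is $\cC_\xi$ or, in the projective case, its
subcategory with colors in $\rho+Y$. The link invariants lie in $\ZZ[\xi]$ by
(J1). Eq.~(\ref{Delta}) holds in both cases, because $\rho+w\rho\in Y$, and it
shows that $\Delta_+/\Delta_-$ is a root of unity. So Theorem~\ref{cat}
applies.
\end{proof}

For the remaining parts we need a formula for one surgery. Let $M'$ be obtained
by surgery on a knot $K$ in a \QHS\ $M$. Suppose that its self-linking number
$s$ is nonzero and lies in $\ZZ_{(p)}$, and let $\eta$ be the sign of $s$. The
linking matrix of $M'$ is congruent to $B\oplus(s)$ by a rational unitriangular
matrix. So for admissible $\xi$ of $p$-power order, eqs.~(\ref{tau}) and
(\ref{Delta}) give
\begin{equation}\label{surg}
\tau(M',L)=\frac{\beta_s}{g_\eta}\,
\Av\Big(\xi^{sQ(\la)}\,z^\rho\,\theta_\la^{-s}\,\tau(M,K_\la\cup L)\Big),
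\qquad \beta_s=(-\eta)^N\,t^{(3\eta-s)Q(\rho)}.
\end{equation}
If $p\nmid\det B$, or if $K$ has zero linking numbers with $L_0$, then the
unitriangular matrix has entries in $\ZZ_{(p)}$, and therefore
\begin{equation}\label{gam}
\gamma(M')=\gamma(M)\,g_s/g_\eta.
\end{equation}

\begin{proof}[Proof of part (2)]
Fix a prime $p_0\nmid b$. After adding a $+1$-framed unknot to $L_0$, the form
$B$ modulo $p_0$ is nondegenerate and not alternating, so it has an orthogonal
basis. Since $SL_m(\ZZ)\to SL_m(\ZZ/p_0)$ is onto, handle slides make $B$
diagonal modulo $p_0$. Let $M_j$ be the result of surgery on the first $j$
components. Then $p_0$ does not divide $b'=\prod_j|H_1(M_j,\ZZ)|$. Put
$R=\ZZ[1/b']$. The self-linking number of each component in the preceding
manifold is a ratio of consecutive leading minors of $B$, so it lies in
$R^\times$.

We construct, by induction on $j$, series $Z(M_j,L)\in R[[h]]$ which satisfy
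(\ref{main2}) for all $p\nmid b'$. We start with $Z(S^3,L)=J_L$. Let $K$ be the
next component, let $s$ be its self-linking number in $M_j$, and let $F$ be
given by Proposition~\ref{links} for $K\cup L\subset M_j$. Put
\begin{equation}\label{step}
Z(M_{j+1},L)=\beta_s\,Z(M_j)\,\cT_s(F).
\end{equation}
By Lemmas \ref{unit} and \ref{local}(b),
$g_s\cT_s(F)(\xi)=\Av\big(\xi^{sQ(\la)}z^\rho[\la]F\big)$. Together with
(\ref{surg}) and (\ref{gam}), this proves (\ref{main2}) for $M_{j+1}$.

By (\ref{gam}) and Lemma~\ref{gauss}, $\gamma(M;\xi)\ne0$ for large orders. So
by (\ref{newton}), eq.~(\ref{main2}) for a single prime determines $Z(M,L)$. Any
two choices of the presentation work for all large primes, so they give the same
series. Since $p_0$ was arbitrary, the coefficients lie in $\ZZ[1/b]$ and
(\ref{main2}) holds for all $p\nmid b$.
\end{proof}

We can now justify the first claim of Remark~\ref{rem}. If $p\nmid2dD$, then $Q$
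is nondegenerate modulo $p$. So $g_s=\big(\frac sk\big)^\ell g_1$ for a $p$-adic
unit $s$, and (\ref{gam}) gives $\gamma=\big(\frac bk\big)^\ell$. The two
versions of $\tau$ agree because $Y$ maps onto $X/kX$, while $J_L(\xi)$ is
$kX$-periodic by Lemma~\ref{knot}.

\begin{corollary}\label{taylor}
Let $M$ be a \QHS\ with $p\nmid|H_1(M,\ZZ)|$, and let $K\subset M$ have
self-linking number zero. Let $M'$ be obtained by surgery on $K$ with its
framing changed by an integer $u$ prime to $p$. If $\xi$ is admissible of
$p$-power order, then the expansion of $G(\la)=z^\rho Z(M,K_\la\cup L)$ at $\xi$
lies in $\cM_\xi$, and the expansion of $Z(M',L)$ is $\beta_u\Lambda_u(G)$.
\end{corollary}

\begin{proof}
By Proposition~\ref{links} and the uniqueness of $Z$, we have
$G=Z(M)z^\rho[\la]F$. The argument for (\ref{step}) gives
$Z(M',L)=\beta_uZ(M)\cT_u(F)$. Now apply Lemma~\ref{unit}.
\end{proof}

\begin{proposition}\label{split}
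The series $Z_p(M,L)$ of part (3) exists if $M$ is obtained by surgery on a link
$K_1\cup\dots\cup K_m\subset S^3$ with a diagonal linking matrix.
\end{proposition}

\begin{proof}
Let $s_1,\dots,s_m$ be the framings, which are nonzero. From now on give the
$K_j$ framing zero and color $\la_j$, and put
\[
G_0(\la_1,\dots,\la_m)=t^{\br{\rho,\la_1+\dots+\la_m}}\,
J_{K_1\cup\dots\cup K_m\cup L}.
\]
Choose $r$ so that all roots of unity in the annulus $r\le|h|<1$ are admissible
and have order at least $k_0(s_j)$ for every $j$.

Fix one such root $\xi$, of order $k$. Let $G_0^\xi$ be the expansion of $G_0$ at
$\xi$. We claim that the functions
\[
G_j^\xi(\la_{j+1},\dots,\la_m)=\Lambda_{s_j}\big(G^\xi_{j-1}\big),
\]
where $\Lambda_{s_j}$ acts on the variable $\la_j$, are well defined. That is,
$G_{j-1}^\xi$ lies in $\cM_\xi$ as a function of $\la_j$ when the later colors
are fixed.

Call a function \emph{elementary of level $j$} if it is the expansion at $\xi$
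of
\[
t^{\br{\rho,\la_{j+1}+\dots+\la_m}}\,
Z\big(M^*,\,K_{j+1}\cup\dots\cup K_m\cup L\cup L^*\big).
\]
Here $M^*$ is obtained by surgery on $K_1,\dots,K_j$ with some framings prime to
$p$, and $L^*$ consists of meridians of these knots with fixed colors. The
linking numbers vanish, so $K_{j+1}$ has self-linking number zero in $M^*$. By
Corollary~\ref{taylor}, an elementary function $f$ of level $j$ lies in
$\cM_\xi$ as a function of $\la_{j+1}$. Property (J2) holds for $\tau$, and hence
for $Z$. So the same corollary shows that $\beta_u\Lambda_u(\chi_\nu f)$ is
elementary of level $j+1$ whenever $p\nmid u$.

We prove by induction that, modulo any power of $\ep$, the function $G^\xi_j$ is
a finite $\CC_p[[\ep]]$-linear combination of elementary functions of level $j$.
This is clear for $j=0$. Suppose that it holds for $j$. Membership in $\cM_\xi$
is a condition on each coefficient separately, so $G_j^\xi\in\cM_\xi$ and
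$G_{j+1}^\xi$ is defined. Let $G_j^\xi\equiv f\pmod{\ep^{2n}}$, where $f$ is such
a combination. By Lemma~\ref{local}(a),(d),
\[
G^\xi_{j+1}\equiv\Lambda_{s_{j+1}}(f)\equiv\sum_ua_u\Lambda_u(\chi f)
\pmod{\ep^n}.
\]
All these $u$ are congruent to 1 modulo $k$, hence prime to $p$. This completes
the induction and proves the claim.

Now we apply Proposition~\ref{annulus} to the variables $\la_1,\dots,\la_m$ in
turn. By (J1), $|G_0|_r\le1$ for all colors. The constants $r'$ and $C'$ do not
depend on the function, so condition (i) persists, uniformly in the remaining
colors. Condition (ii) is the claim just proved. We arrive at $G_m\in\cE$, whose
expansion at every $\xi$ of large order is $G_m^\xi$. By Lemma~\ref{local}(b),
\[
G_m(\xi)=(g_{s_1}\cdots g_{s_m})^{-1}
\Av\Big(\xi^{\sum s_jQ(\la_j)}\,G_0\big|_{t=\xi}\Big).
\]
Comparing this with (\ref{surg}) and (\ref{gam}), we see that
$Z_p(M,L)=\beta_{s_1}\cdots\beta_{s_m}G_m$ satisfies (\ref{main3}).
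\end{proof}

To pass to a general \QHS\ we use the following fact.

\begin{lemma}[T.~Ohtsuki \cite{Oh}]\label{diag}
For every \QHS\ $M$ there are lens spaces $M_1,\dots,M_n$, each obtained by an
integer surgery on the unknot, such that $M\#M_1\#\cdots\#M_n$ is obtained by
surgery on a link with a diagonal linking matrix.
\end{lemma}

\begin{proof}[Proof of part (3) and of Corollary \ref{iwasawa}]
Let $M_i$ be the $s$-surgery on the unknot, and let $L_i\subset M_i$ be a
meridian of color $\nu$. By (J2), (\ref{surg}), (\ref{gam}) and
Lemma~\ref{gauss}, eq.~(\ref{main3}) holds with
\begin{equation}\label{lens}
Z_p(M_i,L_i)=\beta_s\,\psi^{-1}\sum_w\sgn(w)\,\cL_s(z^{\rho+w\nu}).
\end{equation}
Take $\nu=(2|s|-1)\rho$. Then $\rho+\nu\in sX$, so the term with $w=1$ is a power
of $t$. No other term has the same exponent, because
$Q(\rho+w\nu)<Q(\rho+\nu)$ for $w\ne1$. Distinct powers $t^a$ with
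$a\in\ZZ_{(p)}$ are linearly independent modulo $p$. So the sum in (\ref{lens})
is nonzero modulo $p$, and so is $\psi$. By the Weierstrass preparation theorem,
such a series is a unit of $\ZZ_p[[h]]$ times $h^j(1+pP(h^{-1}))$, where $P$ is a
polynomial over $\ZZ_p$. Hence it is invertible in $\cE$.

By Lemma~\ref{diag} and Proposition~\ref{split}, the connected sum of $(M,L)$
with the pairs $(M_i,L_i)$ has a series $Z_p$. We divide it by the invertible
elements (\ref{lens}). By (\ref{gam}) and Lemma~\ref{gauss}, for large orders
$\gamma$ is nonzero and has valuation $\ell\,v_p(|H_1|)/2$, both for the
connected sum and for each $M_i$. So the same is true for $M$. Since $\tau$ and
$\gamma$ are multiplicative, the quotient satisfies (\ref{main3}). Uniqueness
and Corollary~\ref{iwasawa} now follow from (\ref{newton}).
\end{proof}

\appendix
\section*{Appendix}
\section{Dependence of the link invariant on one color}

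Here we prove Lemma~\ref{knot}. Put $v=t^D$ and $\cA=\ZZ[t^{\pm1}]$. Let
$U^\pm_\cA$ be Lusztig's divided power forms of the two halves of the quantum
group. They preserve a lattice in each simple module. For $\nu\in X$ let $k_\nu$
act on the weight $\mu$ by $v^{(\nu,\mu)}$.

We recall the form of the braiding \cite[Ch.~6--8]{Ja}, \cite{HL}. It is the
flip composed with $v^{(\,\cdot\,,\,\cdot\,)}\Theta$. The first factor acts on a
pair of weights $\mu,\nu$ by $v^{(\mu,\nu)}$, and $\Theta=\sum_ae_a\otimes f_a$.
Here $a$ runs over multi-indices, $f_a$ is the PBW basis of $U^-_\cA$, and $e_a$
is the dual basis for the Drinfeld pairing. The explicit formula for $e_a$ shows
that $e_a\in h^{|a|}U^+_\cA$. The inverse of $\Theta$ has the same form up to
units of $\cA$, with the root vectors in the opposite order. We use the same
letters for its terms.

The $\cA$-span of the elements $f_ak_\nu$ is a Hopf algebra. By duality so is
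the span of the $k_\nu e_a$, and the pairing between the two takes values in
$\cA$. The commutation rule of the quantum double involves only this pairing, the
coproducts and the antipode. Therefore the $\cA$-span of all products
$f_ak_\nu e_{a'}$ is an algebra.

Put $\la_0=\la-\rho$. Consider a word of weight zero in the $e_a$ and $f_a$,
whose letters $f_a$ have total weight $-\delta$. By what we have just said, it
acts on the highest weight vector by a scalar
\begin{equation}\label{hc}
\sum_\nu c_\nu\,v^{(\nu,\la_0)},\qquad c_\nu\in\cA,
\end{equation}
where the $c_\nu$ do not depend on $\la$. Only $\nu\equiv\delta\pmod{2X}$ occur.
Indeed, if we write the word in Chevalley generators, then each generator $F_i$
is removed by a commutator $[E_i,F_i]$, which is a multiple of
$k_{\alpha_i}-k_{-\alpha_i}$.

Present $K\cup L$ as a closed braid whose first strand belongs to $K$, and cut
that strand open. Then $J_{K_\la\cup L}/[\la]$ is the scalar by which the tangle
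acts on the highest weight vector, corrected for the framings. We write it as a
sum over states. A state assigns a multi-index $a$ to each crossing and a weight
vector from a basis of the lattice to each edge of $L$. It determines a weight
$\mu_x$ on each edge $x$ of $L$ and a weight $\la_0+\mu_x$ on each edge $x$ of
$K$, where $\mu_x$ does not depend on $\la$. In a state which contributes, the
total weight is conserved at the crossings and $\mu_x=0$ at both open ends. So
the $\mu_x$ form an $X$-valued 1-cycle on the planar diagram.

The contribution of a state is an element of $\cA$ times the following functions
of $\la$.
\begin{itemize}
\item The word read along $K$ gives a factor (\ref{hc}).
\item The closing arcs give powers of $q^{(\rho,\la_0)}$.
\item The self-crossings of $K$ give factors $v^{\pm(\la_0,\la_0)}$. The framing
correction cancels them and leaves a power of $q^{(\rho,\la_0)}$.
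\item Each passage of $K$ through a crossing gives $v^{\pm(\mu_x,\la_0)}$. Here
$x$ is the outgoing edge of the other strand at a positive crossing, and its
incoming edge at a negative crossing.
\end{itemize}
Push the curve $K$ slightly to its left in the plane. At a passage where $K$
carries the letter $e_a$, the new curve meets the edge $x$ just described. At a
passage where $K$ carries $f_a$, it meets the other edge of the same strand,
whose weight differs from $\mu_x$ by $\pm$ the weight of $f_a$. A closed plane
curve has zero intersection number with a cycle. So the sum of the $\mu_x$ over
all passages is congruent to $\delta$ modulo $2X$.

Together with (\ref{hc}), this shows that the contribution of a state is an
$\cA$-linear combination of the functions $v^{(2\mu,\la)}=z^\mu$, $\mu\in X$. For
each color its value is divisible by $h^n$, where $n$ is the sum of $|a|$ over
the crossings. By (\ref{madic}) it lies in $\mm^n$. There are finitely many
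states for each $n$, so the state sum converges to an element $F\in\cP_\ZZ$.\qed

\end{document}
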